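\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\se}{\mathsf e}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\Dw}{\nabla_{\!\omega}}
\newcommand{\pv}{\operatorname{p.v.}}
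\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Entire fractional minimal surfaces of arbitrary local shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that entire $s$-minimal surfaces can have any local shape. For every $s\in(0,1)$ and $n\ge6$, every smooth hypersurface of $\R^n$ is, in a fixed neighborhood of any of its points, a $C^k$ limit of properly embedded hypersurfaces with $H_s=0$ everywhere. In every dimension $n\ge2$, it has contact of any prescribed order with such a hypersurface. Our surfaces consist of infinitely many sheets. When the sheets are close to one another they are governed by the $p$-Laplace equation with $p=s<1$, which is hyperbolic, and for $n\ge6$ we realize the solutions of this equation with small compactly supported Cauchy data as limits of entire $s$-minimal surfaces.
\end{abstract}

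\maketitle

\section{Introduction}

Since the work of Caffarelli, Roquejoffre and Savin \cite{CRS}, much of the theory of nonlocal minimal surfaces has been about rigidity. Minimizing cones are flat in $\R^2$ \cite{SV}. Stable cones are flat in $\R^3$ for small $s$ \cite{Tsi}, and in dimensions $3$ to $7$ for $s$ close to $1$ \cite{DSTV}, while singular minimizers have just been found in dimensions $7$ and $8$ \cite{Pal,NP,dPW}. Some rigidity survives without stability: Cozzi and Thompson \cite{CT} proved a half-space theorem for all smooth solutions.

Entire solutions, on the other hand, have been found one family at a time. D\'avila, del Pino and Wei \cite{DPW} constructed the fractional Lawson cones and, for $s$ close to $1$, a catenoid and a two-sheeted surface. Helicoids are $s$-minimal \cite{CDD}, min-max theory gives closed examples in compact manifolds \cite{CFS}, and del Pino and Wei \cite{dPW} obtained a nonaffine entire graph in $\R^9$. Gambicchia, Novaga and Talluri \cite{GNT} recently added an example of a different nature, made of infinitely many concentric spheres. Each sphere has positive curvature, and is held in equilibrium by the others.

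This example raises the question of which shapes can be held in equilibrium in this way. We show that locally all of them can, exactly at the level of jets and, for $n\ge6$, approximately on open sets. Nothing similar is true of classical minimal surfaces, whose $C^2$ limits have zero mean curvature. The closest result we know is the theorem of Dipierro, Savin and Valdinoci \cite{DSV} that all functions are locally $s$-harmonic up to a small error. There the equation is linear and is imposed only in a ball, and the flexibility comes from the exterior data. Here the equation holds on the whole surface, so there are no data to choose.

\subsection{Notation and main results}
Throughout, $s\in(0,1)$ and $n=d+1\ge2$. Points of $\R^n$ are written $X=(x,t)$ with $x\in\R^d$, and $\jx=(1+|x|^2)^{1/2}$. By an \emph{entire $s$-minimal surface} we mean a properly embedded $C^2$ hypersurface which is the boundary of an open set $E$ and satisfies
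\[
 H_s(X,E):=\pv\int_{\R^n}\frac{\one_{\R^n\setminus E}(Y)-\one_E(Y)}{|X-Y|^{n+s}}\,dY=0\qquad\text{for every }X\in\partial E .
\]
Such surfaces are smooth by the bootstrap argument of \cite{BFV}, but we do not use this. After a rigid motion, a smooth hypersurface is given near any of its points by the graph of a function $g$ as in the following statements.

\begin{theorem}\label{thm:main}
Let $n\ge6$ and $k\ge2$. Let $g$ be smooth near $0\in\R^d$, with $g(0)=0$ and $\nabla g(0)=0$. There is $r>0$ with the following property. For every $\eta>0$ there is an entire $s$-minimal surface in $\R^n$, one of whose connected components is the graph of a bounded function $u:\R^d\to\R$ with
\[
 \|u-g\|_{C^k(B_r)}<\eta .
\]
\end{theorem}

The radius $r$ does not depend on $\eta$. Thus, for instance, a fixed spherical cap is a limit of entire $s$-minimal surfaces. At a single point we obtain an exact statement, in all dimensions.

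\begin{theorem}\label{thm:jets}
Let $n\ge2$ and $k\ge2$, and let $g$ be as above. There is an entire $s$-minimal surface in $\R^n$, one of whose connected components is the graph of a bounded function $u:\R^d\to\R$ with the same Taylor polynomial of order $k$ at $0$ as $g$.
\end{theorem}

Hence entire $s$-minimal surfaces satisfy no local differential equation or inequality, of any order. The theorem also shows that the half-space theorem has no analogue for a single component.

Theorem \ref{thm:main} follows from a description of surfaces with many sheets. Call $h:\R^n\to\R$ \emph{admissible} if it is of class $C^2$, bounded together with its first and second derivatives, and $|\nabla h|\le1/4$. Then the graphs
\[
 \Sigma_t=\{(x,t+h(x,t)):x\in\R^d\},\qquad t\in\R,
\]
foliate $\R^n$. For $0<\eps\le1$, let $E_{\eps,t}(h)$ be the union, over all even integers $j$, of the regions between $\Sigma_{t+(j-1)\eps}$ and $\Sigma_{t+j\eps}$, and set
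\[
 \cH_\eps(h)(x,t):=H_s\bigl((x,t+h(x,t)),E_{\eps,t}(h)\bigr).
\]
If $\cH_\eps(h)\equiv0$, then $\bigcup_{j\in\Z}\Sigma_{t+j\eps}$ is an entire $s$-minimal surface for every $t$. As $\eps\to0$, the relevant equation turns out to be
\begin{equation}\label{eq:wave}
 \dv F'(\nabla\psi)=0,\qquad F(P):=(1+|\bar P|^2)^{s/2}(1+P_n)^{1-s},\quad P=(\bar P,P_n)\in\R^d\times\R .
\end{equation}
Its linearization at $\psi=0$ is the wave equation $(1-s)\partial_t^2\psi=\Delta_x\psi$.

\begin{theorem}\label{thm:waves}
Let $n\ge6$ and $k\ge2$. There are $k_0\in\mathbb N$ and $\delta_0>0$ with the following property. Let $g_0,g_1\in C_c^\infty(B_1)$ have $C^{k_0}$ norm at most $\delta_0$, and let $\psi$ be the global solution of \eqref{eq:wave} with $\psi(\cdot,0)=g_0$ and $\partial_t\psi(\cdot,0)=g_1$. Then for all small $\eps$ there is an admissible $h_\eps$ with $|h_\eps|\le C\jx^{-1}$ such that
\[
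 \cH_\eps(h_\eps)\equiv0,\qquad \lim_{\eps\to0}\|h_\eps-\psi\|_{C^k(\R^n)}=0 .
\]
Conversely, for every $n\ge2$, any $C^1_{\rm loc}$ limit as $\eps\to0$ of admissible solutions of $\cH_\eps(h_\eps)\equiv0$ is a weak solution of \eqref{eq:wave}.
\end{theorem}

This explains the flexibility: the shape of one sheet is a Cauchy datum for a hyperbolic equation.

\begin{remark}
If $\phi(x,t+\psi(x,t))=t$, a change of variables turns $\int F(\nabla\psi)$ into $\int|\nabla\phi|^s$. So \eqref{eq:wave} is the equation $\dv(|\nabla\phi|^{s-2}\nabla\phi)=0$ for a function whose level sets are the sheets. Its radial solution $|X|^{(n-s)/(1-s)}$ should describe the spheres of \cite{GNT} at infinity; we do not prove this.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{thm:main} holds for $n\le5$. For $n\le4$ a different idea is probably needed, since small solutions of quasilinear wave equations in at most three space dimensions generally blow up \cite{John}. All our surfaces have infinitely many components, and we make no claim about their stability.
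\end{remark}

\subsection{Plan of the paper}
In Section \ref{sec:setting} we compute the linearization of $\cH_\eps$ and write $\cH_\eps$ in divergence form, with bounds independent of $\eps$. The linearization is indefinite, and its symbol vanishes on a hypersurface. In Section \ref{sec:existence} we nevertheless correct approximate solutions to exact ones. The main idea is to look for the correction in the form $(x\cdot\nabla_x+\text{const})w$, which makes the equation coercive in $w$. In Section \ref{sec:limit} we pass to the limit $\eps\to0$ and prove Theorems \ref{thm:waves} and \ref{thm:main}. Theorem \ref{thm:jets} is proved in Section \ref{sec:jets}, by a separate argument based on a conservation law.

Several tools come from elsewhere. We use multipliers in the manner of Friedrichs and Morawetz \cite{Fri,Mor}, Kato's method for locally coercive equations \cite{Kato}, and Klainerman's vector fields and global existence theorem \cite{Kla}. Equation \eqref{eq:wave} arises as in the Cauchy--Born rule for crystals \cite{BLL}. In Section \ref{sec:jets} a space variable plays the role of time, following Kirchg\"assner \cite{Kir}. Interactions among finitely many sheets appear in \cite{DPW}, and periodic surfaces of constant nonlocal mean curvature bifurcating from parallel hyperplanes are constructed in \cite{CFSW,MNT}.

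\section{Setting and preliminary results}\label{sec:setting}

Constants $c,C>0$ depend only on $n$, $s$ and the number of derivatives involved, unless we say otherwise. They never depend on $\eps$. We write $\langle f,g\rangle$ for the $L^2$ pairing, $\zeta=(\xi,\vartheta)$ for the variable dual to $(x,t)$, and
\[
 K(z,\tau):=(|z|^2+\tau^2)^{-(n+s)/2}.
\]

\subsection{The linearized operator}
Equally spaced hyperplanes have zero curvature by symmetry. Moving one of them changes the sign of $\one_{\R^n\setminus E}-\one_E$ in the region it sweeps. Therefore
\begin{equation}\label{eq:H}
 \cH_1(h)(x,t)=-2\sum_{j\in\Z}(-1)^j\pv\int_{\R^d}\int_0^{h(x+z,t+j)-h(x,t)}K(z,j+\tau)\,d\tau\,dz .
\end{equation}
For admissible $h$ this converges absolutely, except for the principal value at $z=0$, $j=0$, and defines a bounded continuous function. The case of general $\eps$ follows by scaling. We set
\[
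 \cF_\eps(h):=\eps^{s-1}\cH_\eps(h).
\]
By \eqref{eq:H}, the derivative of $\cF_\eps$ at $0$ is the Fourier multiplier $\Lambda_\eps(\zeta)=\eps^{-2}\Lambda(\eps\zeta)$, where
\[
 \Lambda(\xi,\vartheta):=2\sum_{j\in\Z}(-1)^j\int_{\R^d}\bigl(1-\cos(\xi\cdot z+\vartheta j)\bigr)K(z,j)\,dz .
\]
We compare it with the positive symbol $\se_\eps:=\se_\eps^\parallel+\se_\eps^\perp$, where
\[
 \se^\parallel_\eps(\xi):=\min\{|\xi|^2,\eps^{s-1}|\xi|^{1+s}\},\qquad \se^\perp_\eps(\vartheta):=\eps^{-2}|e^{i\eps\vartheta}-1|^2 .
\]
As usual, $S^\nu$ denotes the smooth symbols with $|\partial^\beta\sigma(\xi)|\le C_\beta\langle\xi\rangle^{\nu-|\beta|}$.

\begin{lemma}\label{lem:symbol}
We have
\begin{equation}\label{eq:symbol}
 \Lambda_\eps\ge-C\se_\eps^\perp,\qquad \tfrac12\,\xi\cdot\nabla_\xi\Lambda_\eps-\tfrac s4\Lambda_\eps\ge c\,\se_\eps .
\end{equation}
For $0<\vartheta<\pi$, the function $\Lambda(\cdot,\vartheta)$ is an elliptic symbol in $S^{1+s}$, and a smooth function of $|\xi|^2$ with positive derivative. It vanishes on a sphere $\{|\xi|=\kappa(\vartheta)\}$, where $\kappa$ is positive, continuous, and tends to $0$ as $\vartheta\to0$.
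\end{lemma}

\begin{proof}
By scaling and periodicity we may take $\eps=1$ and $|\vartheta|\le\pi$. Put $\zeta_l=(\xi,\vartheta+l\pi)$. Write $K=c\int_0^\infty u^{-1-s/2}G_u\,du$, where $G_u$ is the heat kernel of $\R^n$. Poisson summation in $j$ gives
\[
 \Lambda=c\int_0^\infty u^{-1-s/2}\sum_{l\text{ odd}}\bigl(e^{-u l^2\pi^2}-e^{-u|\zeta_l|^2}\bigr)du
 =c_0\sum_{l>0\text{ odd}}\bigl(|\zeta_l|^s+|\zeta_{-l}|^s-2(l\pi)^s\bigr),
\]
with $c_0>0$. The exchange of sum and integral is justified once $l$ is paired with $-l$. Since $2-(1+u)^s-(1-u)^s$ is comparable to $u^2$ on $[-1,1]$, we get
\begin{equation}\label{eq:xi0}
 c\vartheta^2\le-\Lambda(0,\vartheta)\le C\vartheta^2 .
\end{equation}
Moreover $\xi\cdot\nabla_\xi\Lambda=s\Theta$, where
\[
 \Theta:=c_0\sum_{l\text{ odd}}|\xi|^2|\zeta_l|^{s-2}\ge c\,\se_1^\parallel(\xi).
\]
The lower bound follows by keeping the terms with $|l|\le1+|\xi|$. Finally, $1-u^{s/2}\le1-u$ on $[0,1]$ gives $|\zeta_l|^s-|\vartheta+l\pi|^s\le|\xi|^2|\zeta_l|^{s-2}$. Hence
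\[
 0\le\Lambda(\xi,\vartheta)-\Lambda(0,\vartheta)\le\Theta .
\]
Thus $\Lambda\ge\Lambda(0,\vartheta)$ and $\frac12\xi\cdot\nabla_\xi\Lambda-\frac s4\Lambda\ge\frac s4(\Theta-\Lambda(0,\vartheta))$, which proves \eqref{eq:symbol}.

If $0<\vartheta<\pi$, no $\zeta_l$ vanishes, and the symbol estimates follow by differentiating the series. Integrating the lower bound for $\Theta$ along rays gives $\Lambda(\xi,\vartheta)\ge\Lambda(0,\vartheta)+c\,\se_1^\parallel(\xi)$. Together with \eqref{eq:xi0}, this yields the remaining assertions.
\end{proof}

\subsection{The divergence form}
A \emph{bond} is a quadruple $\omega=(z,j,a,b)$, where $z\in\R^d$, $j$ is a positive odd integer, and $a,b\in[0,1]$. It labels a pair of points in two layers of opposite phases. Put
\[
 \ell=j+b-a,\qquad r=(|z|^2+\ell^2)^{1/2},
\]
and let $\lambda$ be the measure $K(z,\ell)\,dz\,da\,db$, summed over $j$. Its image under $\omega\mapsto(z,\ell)$ has density $\dist(\ell,2\Z)K(z,\ell)$ on $\{\ell>0\}$. Hence $\lambda$ is \emph{finite}, $\lambda(\{r<\rho\})\le C\rho^{1-s}$, and the marginal of $\lambda$ in $z$ has density at most $C|z|^{-d-s}$. The sign $\iint$ without limits denotes integration with respect to $dX\,d\lambda(\omega)$.

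Let $\partial_\eps f(x,t)=\eps^{-1}(f(x,t+\eps)-f(x,t))$ and $y=x+\eps z$. We define $\Dw f(X)=(p,q_1,q_2)$ by
\[
 q_1=\partial_\eps f(x,t),\qquad q_2=\partial_\eps f(y,t+\eps j),
\]
\begin{equation}\label{eq:p}
 rp=\frac{f(y,t+\eps j)-f(x,t+\eps j)}\eps+(1-a)q_1+\sum_{i=1}^{j-1}\partial_\eps f(x,t+\eps i)+bq_2 .
\end{equation}
The coefficients of the vertical differences in \eqref{eq:p} are nonnegative, with sum $\ell\le r$. So $|p|\le\sqrt2\,\|\nabla f\|_{L^\infty}$ and, for every $\omega$,
\begin{equation}\label{eq:Lq}
 \|\Dw f\|_{L^q(\R^n)}\le C\|\nabla f\|_{L^q(\R^n)},\qquad q=1,2,\infty .
\end{equation}
The operator $\Dw$ is a Fourier multiplier. By \eqref{eq:p}, its symbol $m_{\eps,\omega}$ satisfies
\[
 |m_{\eps,\omega}|^2\le C\se_\eps^\perp+C\eps^{-2}\min\{r^{-2},\eps^2|\xi|^2\}.
\]
The bounds on $\lambda$ give $\int\min\{r^{-2},M^2\}\,d\lambda\le C\min\{M^2,M^{1+s}\}$. Therefore
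\begin{equation}\label{eq:L2}
 \int|m_{\eps,\omega}|^2d\lambda\le C\se_\eps,\qquad \iint|\Dw f|^2\le C\|f\|^2,\qquad\text{where }\ \|f\|^2:=\int\se_\eps|\hat f|^2d\zeta .
\end{equation}
Finally, let
\[
 \Psi(p,q_1,q_2):=(1+q_1)(1+q_2)\frac{K(z,\ell+rp)}{K(z,\ell)}=\frac{(1+q_1)(1+q_2)}{(1+2p\ell/r+p^2)^{(n+s)/2}} .
\]
We omit its dependence on $\omega$. Each derivative of $\Psi$ is bounded on $[-\frac12,\frac12]^3$, uniformly in $\omega$.

\begin{proposition}\label{prop:weak}
For admissible $h$ and $f\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:weak}
 \langle\cF_\eps(h),f\rangle=\iint\Psi'(\Dw h)\cdot\Dw f .
\end{equation}
\end{proposition}

\begin{proof}
The right-hand side converges absolutely by \eqref{eq:Lq}. Fix $t$, put $t_i=t+i\eps$, and let $S_i$ be the layer between $\Sigma_{t_i}$ and $\Sigma_{t_{i+1}}$. We parametrize $S_i$ by
\[
 (x,a)\mapsto\bigl(x,\ t_i+h(x,t_i)+a\eps(1+\partial_\eps h(x,t_i))\bigr),\qquad 0<a<1 .
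\]
Let $(p,q_1,q_2)=\Dw h(x,t_i)$. The point of $S_{i+j}$ with parameters $(x+\eps z,b)$ differs from the point of $S_i$ with parameters $(x,a)$ by $\eps(z,\ell+rp)$, and the two Jacobians are $\eps(1+q_2)$ and $\eps(1+q_1)$. Two layers have opposite phases exactly when $j$ is odd. So, in these coordinates, the interaction $|X-Y|^{-n-s}dX\,dY$ between the two phases becomes
\[
 \eps^{1-s}\sum_i\Psi(\Dw h(x,t_i))\,dx\,d\lambda(\omega).
\]
Restrict it to $|z|>\rho$, replace $h$ by $h+\sigma f$, and differentiate at $\sigma=0$; only pairs with a point in a fixed bounded set are affected. The restricted kernel is bounded and integrable. Hence the derivative equals $\sum_i\int\cH^\rho(x,t_i)f(x,t_i)\,dx$, where $\cH^\rho$ is $\cH_\eps(h)$ computed with the restricted kernel. Since the sheets are $C^2$, we have $\cH^\rho\to\cH_\eps(h)$ uniformly as $\rho\to0$. Integrating over $t\in(0,\eps)$ and letting $\rho\to0$ gives \eqref{eq:weak}.
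\end{proof}

Accordingly, the derivative of $\cF_\eps$ at $h$ is the symmetric form
\[
 \cL_h(f,g):=\iint\Psi''(\Dw h)[\Dw f,\Dw g],\qquad\text{and}\qquad \cL_0(f,f)=\int\Lambda_\eps|\hat f|^2d\zeta .
\]

\section{Existence of entire solutions}\label{sec:existence}

In this section $d\ge5$, and $m\ge2n+4$ is fixed. Let $\Omega_{ij}=x_i\partial_j-x_j\partial_i$ for $1\le i<j\le d$. We denote by $Z^\alpha$ the ordered products $\partial_x^I\partial_t^b\Omega^J$, where $I$ and $J$ are words in the $\partial_{x_i}$ and in the $\Omega_{ij}$, and $|\alpha|=|I|+b+|J|$. Any product of these fields is a linear combination of ordered products of at most the same length. We use the norms
\[
 \|w\|_k^2:=\sum_{|\alpha|\le k}\|Z^\alpha w\|^2,\qquad \|g\|_k^*:=\sum_{|\alpha|\le k}\|Z^\alpha g\|^*,\qquad [f]_k:=\max_{|\alpha|\le k}\sup_{\R^n}\,\jx|\nabla Z^\alpha f| ,
\]
where $\|g\|^*=\sup\{\langle g,f\rangle:f\in C_c^\infty,\ \|f\|\le1\}$. Our aim is the following result.

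\begin{theorem}\label{thm:correction}
There is $\sigma_0>0$, independent of $\eps$, with the following property. If $\psi\in C_c^\infty(\R^n)$ satisfies $[\psi]_m\le\sigma_0$ and $\|\cF_\eps(\psi)\|_m^*\le\sigma_0$, then there is an admissible $h$ with $\cH_\eps(h)\equiv0$ and
\[
 \jx\,|\partial^\gamma(h-\psi)|\le C\|\cF_\eps(\psi)\|_m^*\qquad\text{for }|\gamma|\le m-n-2 .
\]
\end{theorem}

We look for $h$ in the form $\psi+Aw$, where
\[
 A:=x\cdot\nabla_x+\frac d2-\frac s4 .
\]
Note that $Z^\alpha A=(A+|I|)Z^\alpha$. The operator $A$ loses a derivative and a power of $\jx$. The first loss will be recovered by integration by parts, and the second by decay.

\subsection{Weighted estimates}
Put $W(X,\omega):=1/\min\{\jx,\langle y\rangle\}\le1$, where $y=x+\eps z$ as before.

\begin{lemma}\label{lem:weighted}
For $f,w\in C_c^\infty(\R^n)$ we have
\begin{gather}
 \jx|Z^\gamma Aw|\le C\|w\|_{|\gamma|+n+1},\label{eq:decay}\\
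 |\Dw f|\le CW[f]_0,\label{eq:pointW}\\
 \iint W^2|\Dw Z^\gamma Aw|^2\le C\|w\|_{|\gamma|+1}^2 .\label{eq:L2W}
\end{gather}
\end{lemma}

\begin{proof}
Since $\se_\eps\ge\min\{|\xi|^2,1\}$, we have
\begin{equation}\label{eq:gradL2}
 \|\nabla_xv\|_{L^2}\le C\|v\|_1 .
\end{equation}
The Sobolev inequality in a unit ball, and on $(\rho,\rho+1)\times\mathbb S^{d-1}\times(t,t+1)$ in polar coordinates, gives the familiar bound
\[
 \jx^{(d-1)/2}|f|\le C\sum_{|\alpha|\le n}\|Z^\alpha f\|_{L^2}.
\]
As $d\ge5$, it follows that $\jx^2|\nabla_xZ^\gamma w|\le C\|w\|_{|\gamma|+n+1}$. Integrating from infinity along horizontal rays gives the same bound for $\jx|Z^\gamma w|$. This proves \eqref{eq:decay}.

The points $x$ and $y$ are joined by a path of length at most $C|x-y|$ which stays outside the open ball of radius $\min\{|x|,|y|\}$. With \eqref{eq:p}, this proves \eqref{eq:pointW}.

For \eqref{eq:L2W}, by \eqref{eq:L2} it is enough to show that $\iint W^2|\Dw(x\cdot\nabla_xv)|^2\le C\|v\|_1^2$. Consider first the horizontal difference in \eqref{eq:p}. If $|x|\le|y|$, then, omitting the last variable,
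\[
 W\,\frac{|y\cdot\nabla_xv(y)-x\cdot\nabla_xv(x)|}{\eps r}\le\frac{|\nabla_xv(y)-\nabla_xv(x)|}{\eps r}+|\nabla_xv(y)| ,
\]
and the other case is symmetric. These terms are controlled by the computation leading to \eqref{eq:L2} and by \eqref{eq:gradL2}. The remaining terms are bounded by averages of vertical translates of $|x||\partial_\eps\nabla_xv|(x,\cdot)$ and $|y||\partial_\eps\nabla_xv|(y,\cdot)$. We have $\|\partial_\eps\nabla_xv\|_{L^2}\le C\|v\|_1$. So, by Jensen's inequality and the symmetry between $x$ and $y$, it remains to check that
\[
 \sup_x\int|x|^2W^2d\lambda\le C .
\]
Now $|x|W\le2$ unless $\langle y\rangle<|x|/2$. In that case $|x|>2$ and $|x-y|\ge|x|/2$, and these bonds contribute at most
\[
 C\eps^s|x|^{2-d-s}\int_{|y|<|x|}\langle y\rangle^{-2}dy\le C.\qedhere
\]
\end{proof}

\subsection{Coercivity}

\begin{lemma}\label{lem:virial}
Let $h,v\in C_c^\infty(\R^n)$ with $h$ admissible, and let $0\le a\le m$. Then
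\[
 \cL_h((A+a)v,v)\ge(c-C[h]_1)\|v\|^2-Ca\|\partial_\eps v\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Integration by parts in $\xi$ gives
\[
 \cL_0((A+a)v,v)=\int\Bigl(\tfrac12\xi\cdot\nabla_\xi\Lambda_\eps-\tfrac s4\Lambda_\eps+a\Lambda_\eps\Bigr)|\hat v|^2d\zeta .
\]
So the case $h=0$ is \eqref{eq:symbol}. By \eqref{eq:L2}, $|(\cL_h-\cL_0)(v,v)|\le C[h]_0\|v\|^2$. It remains to prove that
\begin{equation}\label{eq:dil}
 |(\cL_h-\cL_0)(x\cdot\nabla_xv,v)|\le C[h]_1\|v\|^2 .
\end{equation}
Let $f_\rho(x,t)=f(e^\rho x,t)$. Write $\Dw^\sharp f=(rp,q_1,q_2)$, and let $B(z,\ell;u,q_1,q_2)$ be the Hessian of $(1+q_1)(1+q_2)K(z,\ell+u)$ with respect to $(u,q_1,q_2)$. The quantity $\Dw^\sharp f_\rho$ at $(x,z)$ equals $\Dw^\sharp f$ at $(e^\rho x,e^\rho z)$. Changing variables in $x$ and $z$, we obtain
\[
 \cL_h(v_\rho,v_\rho)=e^{-2d\rho}\iint\frac{B(e^{-\rho}z,\ell;\Dw^\sharp h_{-\rho})[\Dw^\sharp v,\Dw^\sharp v]}{K(z,\ell)} .
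\]
Subtract the same identity for $h=0$ and differentiate at $\rho=0$. On the left we get $2(\cL_h-\cL_0)(x\cdot\nabla_xv,v)$. On the right, no derivative falls on $v$. For $|u|\le r/2$, the homogeneity of $K$ shows that applying $z\cdot\nabla_z$ or $r\partial_u$ to $K(z,\ell+u)$, any fixed number of times, gives a function bounded by $CK(z,\ell)$. The differentiated integrand is therefore at most
\[
 C\bigl(|\Dw h|+|\Dw(x\cdot\nabla_xh)|\bigr)|\Dw v|^2\le C[h]_1|\Dw v|^2 .
\]
Now \eqref{eq:dil} follows from \eqref{eq:L2}.
\end{proof}

Let $\Delta_\Omega=\sum\Omega_{ij}^2$. For $\theta>0$, define
\[
 \cM:=\sum_{a+b+l\le m}\theta^a(-\Delta_x)^a(-\partial_t^2)^b(-\Delta_\Omega)^l .
\]
Since $\Delta_x$ and $\Delta_\Omega$ commute with every $\Omega_{ij}$, we have
\begin{equation}\label{eq:M}
 \langle g,\cM w\rangle=\sum_{|\alpha|\le m}\theta^{|I|}\langle Z^\alpha g,Z^\alpha w\rangle .
\end{equation}

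\begin{proposition}\label{prop:coercive}
There are $\theta,\sigma>0$, independent of $\eps$, such that for all $\psi,w\in C_c^\infty(\R^n)$ with $[\psi]_m\le\sigma$ and $\|w\|_m\le\sigma$, the function $\psi+Aw$ is admissible and
\[
 \langle\cF_\eps(\psi+Aw),\cM w\rangle\ge c\|w\|_m^2-C\|\cF_\eps(\psi)\|_m^*\|w\|_m .
\]
\end{proposition}

\begin{proof}
Put $u=Aw$ and $h=\psi+u$. By \eqref{eq:decay} and $m\ge2n+4$, we have $[u]_{\lfloor m/2\rfloor}\le C\sigma$. In particular $h$ is admissible for small $\sigma$, and $[h]_1\le C\sigma$.

\emph{Step 1: lower order terms.} The operator $\cF_\eps$ commutes with translations and with rotations in $x$. Differentiating \eqref{eq:weak} along these motions gives, for $|\alpha|\ge1$,
\begin{equation}\label{eq:chain}
 \langle Z^\alpha\cF_\eps(h),f\rangle=\sum\iint\Psi^{(l+1)}(\Dw h)[\Dw Z^{\alpha_1}h,\dots,\Dw Z^{\alpha_l}h,\Dw f].
\end{equation}
The sum runs over all partitions of the word $\alpha$ into nonempty subwords. We claim that, for $|\alpha|\le m$,
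\begin{equation}\label{eq:lot}
 \bigl|\langle Z^\alpha\cF_\eps(h)-Z^\alpha\cF_\eps(\psi),f\rangle-\cL_h(Z^\alpha u,f)\bigr|\le C\sigma\|w\|_m\|f\| .
\end{equation}
If $|\alpha|\ge1$, substitute $h=\psi+u$ in the arguments in square brackets in \eqref{eq:chain}. In the terms where all these arguments involve $\psi$, use
\[
 |\Psi^{(l+1)}(\Dw h)-\Psi^{(l+1)}(\Dw\psi)|\le C|\Dw u| .
\]
If $|\alpha|=0$, use Taylor's formula. In both cases, the integrand on the left of \eqref{eq:lot} is bounded by a sum of terms, each equal to $C|\Dw f|$ times a product of at least two factors. One factor is $|\Dw Z^\beta u|$ with $|\beta|\le m-1$, and we choose it of highest order among those containing $u$. Every other factor is either $|\Dw Z^\gamma\psi|$ with $|\gamma|\le m$, or $|\Dw Z^\gamma u|$ with $|\gamma|\le m/2$. By \eqref{eq:pointW} it is at most $C\sigma W$. The claim follows from the Cauchy--Schwarz inequality, \eqref{eq:L2W} and \eqref{eq:L2}.

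\emph{Step 2: the main terms.} Take $f=Z^\alpha w$ in \eqref{eq:lot}. Lemma \ref{lem:virial} gives, for small $\sigma$,
\begin{equation}\label{eq:mainterm}
 \cL_h(Z^\alpha u,Z^\alpha w)\ge c_1\|Z^\alpha w\|^2-C|I|\,\|\partial_\eps Z^\alpha w\|_{L^2}^2 .
\end{equation}
To absorb the last term, we use the inequality
\begin{equation}\label{eq:interp}
 |\xi|^2\se_\eps^\perp\le\frac4M|\xi|^2\se_\eps+M\vartheta^2\se_\eps,\qquad M\ge1 .
\end{equation}
Indeed, if $\eps|\xi|\ge M$ then $\se_\eps^\perp\le4\eps^{-2}\le4\se_\eps^\parallel/M$. Otherwise $|\xi|^2\le M\se_\eps^\parallel$, and $\se_\eps^\perp\le\vartheta^2$.

Let $N_{a,b,l}$ be the sum of $\|\partial_x^I\partial_t^b\Omega^Jw\|^2$ over $|I|=a$ and $|J|=l$. By \eqref{eq:interp} with $M$ large, the sum of \eqref{eq:mainterm} over the same indices is at least
\[
 \frac{c_1}2N_{a,b,l}-C_1N_{a-1,b+1,l},
\]
where the last term is absent for $a=0$. Multiply by $\theta^a$ with $\theta=c_1/(4C_1)$, and sum over $a+b+l\le m$. The result is at least $c\|w\|_m^2$. We conclude by \eqref{eq:M} and \eqref{eq:lot}, taking $\sigma$ small.
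\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:correction}]
We may assume $\cF_\eps(\psi)\ne0$. Put $\rho=C\|\cF_\eps(\psi)\|_m^*/c$, with the constants of Proposition \ref{prop:coercive}, and choose $\sigma_0\le\sigma$ so small that $\rho\le\sigma$. Let $V_i$ be an increasing sequence of finite-dimensional subspaces of $C_c^\infty(\R^n)$ with dense union. We have $\langle\cF_\eps(\psi+Aw),\cM w\rangle\ge0$ whenever $\|w\|_m=\rho$. By Brouwer's theorem, there are $w_i\in V_i$ with $\|w_i\|_m\le\rho$ and
\[
 \langle\cF_\eps(\psi+Aw_i),\cM v\rangle=0\qquad\text{for all }v\in V_i .
\]
By \eqref{eq:decay}, a subsequence of $\psi+Aw_i$ converges in $C^{m-n-2}_{\rm loc}$ to an admissible $h$ satisfying the required estimate. By dominated convergence in \eqref{eq:weak}, the bounded continuous function $g=\cF_\eps(h)$ solves $\cM g=0$ in the sense of distributions.

Let $g_l$ be the projection of $g$ onto the spherical harmonics of degree $l$ in $x$. It is bounded and $\cM g_l=0$. On $g_l$ the operator $-\Delta_\Omega$ acts as the constant $l(l+d-2)$, so $\cM$ acts as an operator with constant coefficients and symbol at least $1$. Taking the Fourier transform gives $g_l=0$ for every $l$. Hence $g=0$.
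\end{proof}

\section{The continuum limit}\label{sec:limit}

\subsection{The limit equation}
For $f\in C_c^\infty(\R^n)$ and fixed $\omega$, as $\eps\to0$ we have
\[
 \Dw f\to\Dw^0f:=\Bigl(\frac{(z,\ell)}r\cdot\nabla f,\ \partial_tf,\ \partial_tf\Bigr)
\]
in $L^1$, $L^2$ and $L^\infty$. If $P=\nabla\psi(X)$, then
\[
 \int\Psi(\Dw^0\psi)\,d\lambda=(1+P_n)^2\int_0^\infty\dist(\ell,2\Z)\int_{\R^d}K\bigl(z,\bar P\cdot z+(1+P_n)\ell\bigr)\,dz\,d\ell .
\]
Put $\mu=(1+|\bar P|^2)^{1/2}$. The inner integral is $\mu^{-1}$ times the integral of $K$ over a hyperplane at distance $(1+P_n)\ell/\mu$ from the origin. It therefore equals $c\mu^s((1+P_n)\ell)^{-1-s}$, and
\[
 \int\Psi(\Dw^0\psi)\,d\lambda=c_*F(\nabla\psi),\qquad c_*>0 .
\]
Setting $\cF_0(\psi):=-c_*\dv F'(\nabla\psi)$ and differentiating, we find
\begin{equation}\label{eq:weak0}
 \langle\cF_0(\psi),f\rangle=\iint\Psi'(\Dw^0\psi)\cdot\Dw^0f .
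\end{equation}

\begin{lemma}\label{lem:consistency}
If $\psi\in C_c^\infty(\R^n)$ is admissible, then for every $\alpha$
\[
 \limsup_{\eps\to0}\|Z^\alpha\cF_\eps(\psi)\|^*\le\|Z^\alpha\cF_0(\psi)\|_{\dot H^{-1}(\R^n)} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, $\langle Z^\alpha\cF_\eps(\psi),f\rangle=\iint B_\eps\cdot\Dw f$. Here $B_\eps$ is a smooth function of $\ell/r$ and of the vectors $\Dw Z^\gamma\psi$, $|\gamma|\le|\alpha|$, and it vanishes when all these vectors do. For $|\alpha|=0$ we use \eqref{eq:weak} and subtract $\Psi'(0)$, which is allowed because $\int\Dw f\,dX=0$. Let $B_0$ be the same expression with $\Dw^0$ in place of $\Dw$. By \eqref{eq:Lq} and dominated convergence, $B_\eps\to B_0$ in $L^2(dX\,d\lambda)$. In view of \eqref{eq:L2}, it is thus enough to estimate the functional $G_\eps:f\mapsto\iint B_0\cdot\Dw f$.

Its Fourier transform is $\hat G_\eps=\int\hat B_0\cdot\overline{m_{\eps,\omega}}\,d\lambda$. By \eqref{eq:L2},
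\[
 \frac{|\hat G_\eps|^2}{\se_\eps}\le C\int|\hat B_0|^2d\lambda\in L^1(d\zeta).
\]
The left-hand side converges a.e.\ to $|\hat G_0|^2/|\zeta|^2$, where $\langle G_0,f\rangle=\iint B_0\cdot\Dw^0f$. Moreover $G_0$ is the distributional limit of $Z^\alpha\cF_\eps(\psi)$, which is $Z^\alpha\cF_0(\psi)$ by \eqref{eq:weak} and \eqref{eq:weak0}. Since $(\|G_\eps\|^*)^2\le\int|\hat G_\eps|^2/\se_\eps$, dominated convergence concludes the proof.
\end{proof}

\subsection{Approximate solutions}
Equation \eqref{eq:wave} can be written as
\[
 \square\psi=\dv Q(\nabla\psi),\qquad \square:=s(1-s)\partial_t^2-s\Delta_x,
\]
where $Q(P)=F'(P)-F'(0)-F''(0)P=O(|P|^2)$. It is a quasilinear wave equation whose coefficients depend only on $\nabla\psi$. We use Klainerman's global existence theorem in the following form.

\begin{theorem}[\cite{Kla}; see also {\cite[Section 6.5]{Hor}}]\label{thm:kla}
Let $d\ge4$ and $m\in\mathbb N$. There are $k_0$, $\delta_1>0$ and $C$ with the following property. If $g_0,g_1\in C_c^\infty(B_1)$ have $C^{k_0}$ norm at most $\delta\le\delta_1$, then \eqref{eq:wave} has a smooth solution $\psi$ on $\R^n$ with Cauchy data $(g_0,g_1)$. It is supported in $\{|x|\le1+C|t|\}$, and for $|\alpha|\le m$
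\begin{equation}\label{eq:kla}
 \|\nabla Z^\alpha\psi(\cdot,t)\|_{L^2}+(1+|t|)^{(d-1)/2}\|\nabla Z^\alpha\psi(\cdot,t)\|_{L^\infty}\le C\delta .
\end{equation}
\end{theorem}

Fix an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $R\ge1$ put $\chi_R(\cdot)=\chi(\cdot/R)$.

\begin{lemma}\label{lem:cutoff}
Let $d\ge5$, let $\psi$ be as in Theorem \ref{thm:kla} with $\delta$ small, and set $\psi_R=\chi_R(t)\psi\in C_c^\infty(\R^n)$. Then
\[
 [\psi_R]_m+\sup\jx|\psi_R|\le C\delta,\qquad \|\psi_R-\psi\|_{C^m}\le C/R .
\]
Moreover, with a constant $C_\psi$ depending also on $\psi$,
\[
 \|Z^\alpha\cF_0(\psi_R)\|_{\dot H^{-1}}\le C_\psi R^{-1/2}\qquad\text{for }|\alpha|\le m .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:kla}, $|\nabla Z^\alpha\psi|\le C\delta(1+|t|)^{-2}$. Integrating from outside the support gives $|Z^\alpha\psi|\le C\delta(1+|t|)^{-1}$. Since $\jx\le C(1+|t|)$ on the support, the first two estimates follow.

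Next we show that
\begin{equation}\label{eq:psiL2}
 \|Z^\alpha\psi(\cdot,t)\|_{L^2}\le C_\psi .
\end{equation}
We have $\square Z^\alpha\psi=\dv Q_\alpha$, where $\|Q_\alpha(\cdot,t)\|_{L^2}\le C(1+|t|)^{-2}$ by \eqref{eq:kla}. In Duhamel's formula, the space derivatives of $Q_\alpha$ are absorbed by the factor $|\xi|^{-1}$ of the propagator, and so is the time derivative after an integration by parts. These terms are bounded in $L^2$ by $C\int\|Q_\alpha(\cdot,t)\|_{L^2}dt$. What remains is a free wave with smooth compactly supported data, which is bounded in $L^2$ because $d\ge3$. This proves \eqref{eq:psiL2}.

Finally, a direct computation gives $\cF_0(\psi_R)=c_*(\dv V-U)$, with
\begin{align*}
 V&=\chi_RQ(\nabla\psi)-Q(\nabla\psi_R)+\bigl(0,\,2s(1-s)\chi_R'\psi\bigr),\\
 U&=\chi_R'Q_n(\nabla\psi)+s(1-s)\chi_R''\psi .
\end{align*}
Both are supported in $\{R\le|t|\le2R,\ |x|\le CR\}$. By \eqref{eq:kla} and \eqref{eq:psiL2},
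\[
 \|Z^\alpha V\|_{L^2(\R^n)}\le C_\psi R^{-1/2},\qquad\|Z^\alpha U\|_{L^2(\R^n)}\le C_\psi R^{-3/2}.
\]
The function $Z^\alpha\dv V$ is a linear combination of first derivatives of components of the $Z^\beta V$, $|\beta|\le|\alpha|$. By Hardy's inequality, $\|Z^\alpha U\|_{\dot H^{-1}}\le C\||X|Z^\alpha U\|_{L^2}$. The last estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waves}]
Let $m=\max\{2n+4,k+n+2\}$. Take $k_0$ from Theorem \ref{thm:kla}, and $\delta_0$ so small that $[\psi_R]_m\le\sigma_0$ for all $R$. By Lemmas \ref{lem:consistency} and \ref{lem:cutoff},
\[
 \limsup_{\eps\to0}\|\cF_\eps(\psi_R)\|_m^*\le C_\psi R^{-1/2}.
\]
Hence we can choose $R(\eps)\to\infty$ so slowly that $\|\cF_\eps(\psi_{R(\eps)})\|_m^*\to0$. For small $\eps$, Theorem \ref{thm:correction} applied to $\psi_{R(\eps)}$ gives $h_\eps$ with all the required properties.

Conversely, let $\cH_\eps(h_\eps)\equiv0$ and $h_\eps\to\psi$ in $C^1_{\rm loc}$. For each $\omega$ we have $\Dw h_\eps\to\Dw^0\psi$ locally uniformly. By \eqref{eq:Lq} and dominated convergence, we may pass to the limit in \eqref{eq:weak}. By \eqref{eq:weak0}, $\cF_0(\psi)=0$.
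\end{proof}

\begin{proof}[Pro of of Theorem \ref{thm:main}]
Let $\varphi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and put $g_0(x)=\varphi(x)g(2rx)/(2r)$. As $g(0)=0$ and $\nabla g(0)=0$, we have $\|g_0\|_{C^{k_0}}=O(r)$. Fix $r$ so that Theorem \ref{thm:waves} applies with $g_1=0$. The graph of $h_\eps(\cdot,0)$ is a component of the entire $s$-minimal surface $\partial E_{\eps,0}(h_\eps)$, and $h_\eps(\cdot,0)\to g_0$ in $C^k(\R^d)$. A dilation by the factor $2r$ gives the result.
\end{proof}

\section{Prescribed jets in every dimension}\label{sec:jets}

Now let $d\ge1$ and $\eps=1$. We consider only the sheets $t=j+h_j(x)$, $j\in\Z$, so that \eqref{eq:H} defines a sequence $\cH(h)=(\cH(h)_j)_{j\in\Z}$. We regard $x_1$ as a time variable and impose periodicity in all the others. Decay is then replaced by the conservation of a positive quantity.

\subsection{Function spaces}
Write $x=(x_1,x')$. By Lemma \ref{lem:symbol}, we can fix an odd $N$ so large that the numbers
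\[
 \kappa_i:=\kappa(\vartheta_i),\qquad\vartheta_i:=2\pi i/N,\qquad1\le i<N/2,
\]
take at least $k+1$ distinct values. Then fix $b>0$ such that $kb\sqrt d<\min_i\kappa_i$, and such that $|\eta|\ne\kappa_i$ for all $i$ and all $\eta\in b\Z^{d-1}$. If $d=1$, the variable $x'$ is absent and $\eta=0$. Fix also $\beta\in(s,1)$. From now on constants may depend on $N$, $b$ and $\beta$.

Let $\cX$ be the space of sequences $h_j\in C^{k+1,\beta}(\R^d)$, with finite global norms, which are $2\pi/b$-periodic in each component of $x'$ and satisfy
\[
 h_{j+N}=h_j,\qquad h_{-j}=-h_j .
\]
Define $\cY$ in the same way with $C^{k,\beta-s}$. Pairings are taken over one period in $(x',j)$. By \eqref{eq:H}, the operator $\cH$ preserves these symmetries, and $\cH=L+\cN$, where $L$ is the multiplier $\Lambda$ and
\begin{gather*}
 \cN(h)_i(x)=-2\sum_j(-1)^j\pv\int\partial_vG_j\bigl(z,h_{i+j}(x+z)-h_i(x)\bigr)\,dz,\\
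 G_j(z,v):=\int_0^v(v-\tau)\bigl(K(z,j+\tau)-K(z,j)\bigr)\,d\tau .
\end{gather*}

\begin{lemma}\label{lem:N}
For $h,\tilde h$ in a small ball of $\cX$,
\begin{equation}\label{eq:Nlip}
 \|\cN(h)-\cN(\tilde h)\|_\cY\le C(\|h\|_\cX+\|\tilde h\|_\cX)\|h-\tilde h\|_\cX .
\end{equation}
Moreover, for every $a=a(x_1)\in C_c^\infty(\R)$,
\begin{equation}\label{eq:Nflux}
 |\langle\cN(h),a\,\partial_1h\rangle|\le C\|a'\|_{L^1}\|h\|_\cX^3 .
\end{equation}
\end{lemma}

\begin{proof}
For $j\ne0$ and $|v|\le1/2$, the function $\partial_vG_j$ vanishes to second order at $v=0$, and each of its $v$-derivatives is bounded by $CK(z,j)$. As $\sum_{j\ne0}\int K(z,j)\,dz<\infty$, these terms satisfy \eqref{eq:Nlip}.

The function $\partial_vG_0(z,v)$ is $|z|^{-d-s}$ times a smooth odd function of $v/|z|$ with zero derivative at $0$. Pairing $z$ with $-z$, the term $j=0$ becomes
\begin{equation}\label{eq:sing}
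 \int\frac{\delta_zh_i(x)}{|z|^{d+1+s}}\,B\Bigl(\frac{h_i(x+z)-h_i(x)}{|z|},\frac{h_i(x-z)-h_i(x)}{|z|}\Bigr)dz,
\end{equation}
where $\delta_zf(x)=f(x+z)+f(x-z)-2f(x)$, and $B$ is smooth with $B(0,0)=0$. The factor $B(\dots)$ is a locally Lipschitz function of $h\in\cX$ with values in $C^{k,\beta}$, uniformly in $z$. If $\|f\|_{C^{1,\beta}}\le1$, then
\[
 |\delta_zf|\le C\min\{1,|z|^{1+\beta}\},\qquad|\delta_zf(x)-\delta_zf(\tilde x)|\le C\min\{|z|^{1+\beta},|z||x-\tilde x|^\beta\}.
\]
The integral of the last bound against $|z|^{-d-1-s}$ is $C|x-\tilde x|^{\beta-s}$. With Leibniz's rule, this proves \eqref{eq:Nlip} for \eqref{eq:sing}.

For \eqref{eq:Nflux}, put $v=h_{i+j}(x+z)-h_i(x)$. Symmetrizing in the two points and integrating by parts in $x_1$, we get
\[
 \langle\cN(h),a\,\partial_1h\rangle=\sum_{i,j}(-1)^j\int\!\!\int\Bigl(-a'(x_1)G_j+\bigl(a(x_1+z_1)-a(x_1)\bigr)\partial_vG_j\ \partial_1h_{i+j}(x+z)\Bigr)dz\,dx .
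\]
With $\rho=|(z,j)|$, we have
\[
 |v|\le C\|h\|_\cX\min\{\rho,1\},\qquad|\partial_vG_j|\le Cv^2\rho^{-n-s-1},\qquad|G_j|\le C|v|^3\rho^{-n-s-1}.
\]
Also $\int|a(x_1+z_1)-a(x_1)|\,dx_1\le\rho\|a'\|_{L^1}$. Since $\sum_j\int\min\{\rho,1\}^2\rho^{-n-s}dz<\infty$, the estimate follows.
\end{proof}

\subsection{The linear problem}
We use standard facts on a multiplier $\sigma(D)$ with $\sigma\in S^\nu$ (see \cite[Chapter VI]{Ste}). It maps $C^{\gamma+\nu}$ to $C^\gamma$ when both exponents are positive and not integers. Its kernel is rapidly decreasing at infinity, and is $O(|z|^{-d-\max\{\nu,1\}})$ near the origin. If $\sigma$ is real and even and $\nu<2$, then $\sigma(\xi)=\sigma(0)+\int(1-\cos\xi\cdot z)\,\mathsf k(z)\,dz$ with $\int|z|^2|\mathsf k|<\infty$. The computation used for \eqref{eq:Nflux} then gives
\begin{equation}\label{eq:comm}
 |\langle\sigma(D)f,a\,\partial_1f\rangle|\le C\|a'\|_{L^1}\|f\|_{C^1}^2 .
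\end{equation}

Expand $h\in\cX$ in the orthonormal basis obtained by normalizing the functions $\sin(\vartheta_ij)\cos(\eta\cdot x')$ and $\sin(\vartheta_ij)\sin(\eta\cdot x')$. We call an element $\mu$ of this basis \emph{propagating} if $|\eta|<\kappa_i$. There are finitely many of these. Let $y_\mu(x_1)$ be the corresponding coefficients of $h$, let $\varkappa_\mu=(\kappa_i^2-|\eta|^2)^{1/2}>0$, and let $h^\perp$ be the remaining part of $h$. By Lemma \ref{lem:symbol},
\[
 \Lambda(\xi,\vartheta_i)=E_i(\xi)(|\xi|^2-\kappa_i^2),
\]
where $E_i\in S^{s-1}$ is radial and positive, and $1/E_i\in S^{1-s}$. Let $\gamma_\mu>0$ be the value of $E_i$ on $\{|\xi|=\kappa_i\}$, and define
\[
 \cI(x_1):=\sum_\mu\gamma_\mu\bigl(y_\mu'^2+\varkappa_\mu^2y_\mu^2\bigr).
\]
Finally, let $Jh$ be the Taylor polynomial of order $k$ of $h_1$ at $x=0$.

\begin{lemma}\label{lem:linear}
The following facts hold.
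\begin{enumerate}
\item[(i)] For $h\in\cX$ we have $\|h\|_\cX\le C\|Lh\|_\cY+C\sup\cI^{1/2}$ and $|\cI'|\le C\|h\|_\cX\|Lh\|_\cY$.
\item[(ii)] For $h\in\cX$ and $a\in C_c^\infty(\R)$,
\[
 \Bigl|\langle Lh,a\,\partial_1h\rangle-\frac12\int a'\cI\,dx_1\Bigr|\le C\bigl(\|a'\|_{L^1}+\|a''\|_{L^1}\bigr)\|h\|_\cX\|Lh\|_\cY .
\]
\item[(iii)] For $f\in\cY$ supported in $\{|x_1|\le2T\}$, there is a unique $h=\mathcal Rf\in\cX$ with $Lh=f$ and $\cI(0)=0$. We have $|J\mathcal Rf|\le C\|f\|_\cY$. Moreover, $\mathcal R$ is the sum of a compact operator and an operator of norm at most $C$. These constants do not depend on $T$.
\item[(iv)] The map $J$ sends $\ker L$ onto the polynomials of degree at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the frequencies of $h^\perp$, the symbol $1/\Lambda(\cdot,\vartheta_i)$ agrees with an element of $S^{-1-s}$. So $L$ is invertible on this part, and $\|h^\perp\|_\cX\le C\|Lh\|_\cY$. On a propagating mode, the equation $Lh=f$ is equivalent to
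\begin{equation}\label{eq:ode}
 -y_\mu''-\varkappa_\mu^2y_\mu=\varphi_\mu,\qquad\|\varphi_\mu\|_{C^{k-1,\beta}}\le C\|f\|_\cY ,
\end{equation}
where $\varphi_\mu$ is the coefficient of $E_i(D)^{-1}f$. This gives (i).

In (ii) the modes decouple, because $a$ depends only on $x_1$. By \eqref{eq:comm}, the contribution of $h^\perp$ is at most $C\|a'\|_{L^1}\|Lh\|_\cY^2$. For a propagating mode we drop the index and write
\[
 E_i(\xi_1,\eta)=\gamma+\sigma(\xi_1)(\xi_1^2-\varkappa^2),
\]
with $\sigma\in S^{-2}$ real and even. The contribution of this mode is
\[
 \gamma\langle\varphi,ay'\rangle+\bigl\langle\sigma(D)\varphi,(-\partial_1^2-\varkappa^2)(ay')\bigr\rangle
 =\frac\gamma2\int a'(y'^2+\varkappa^2y^2)+\bigl\langle\sigma(D)\varphi,\ a\varphi'-2a'y''-a''y'\bigr\rangle .
\]
Using \eqref{eq:comm} for the term $a\varphi'$, we obtain (ii).

In (iii) we solve \eqref{eq:ode} with zero Cauchy data at $0$. The solution is bounded because $\varphi_\mu$ is rapidly decreasing, and its derivatives at $0$ are given by the equation. This proves existence, uniqueness and the bound for $J\mathcal Rf$. Write $y_\mu=y^1+y^0$ with $y^1=(1-\partial_1^2)^{-1}\varphi_\mu$, so that $\|y^1\|_{C^{k+1,\beta}}\le C\|f\|_\cY$. For fixed $T$ and $\|f\|_\cY\le1$, the functions $y^1$ decay rapidly and uniformly, together with their derivatives of order at most $k$. Hence they are precompact in $C^k\cap L^1$. The function $y^0$ solves $-(y^0)''-\varkappa_\mu^2y^0=(1+\varkappa_\mu^2)y^1$, with Cauchy data opposite to those of $y^1$. So $f\mapsto y^0$ is compact with values in $C^{k+2}$.

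If (iv) fails, there is a nonzero polynomial $P$ of degree at most $k$ with $P(\nabla)h_1(0)=0$ for all $h\in\ker L$. For $\eta\in\{0,b,\dots,kb\}^{d-1}$ and every $i$, the complexified kernel contains
\[
 \sin(\vartheta_ij)\exp\bigl(\mathrm i(\varkappa x_1+\eta\cdot x')\bigr),\qquad\varkappa=(\kappa_i^2-|\eta|^2)^{1/2}.
\]
Since $\sin\vartheta_i\ne0$, for each such $\eta$ we get $P(\mathrm i\varkappa,\mathrm i\eta)=0$ for $k+1$ different values of $\varkappa$. This forces $P=0$, a contradiction.
\end{proof}

\subsection{The nonlinear problem}
We use the Leray--Schauder principle in the following form \cite[Section 9]{Dei}. Let $\Phi$ be defined on a closed ball centered at the origin of a Banach space, and suppose that it is the sum of a strict contraction and a continuous compact map. If $h\ne\tau\Phi(h)$ on the boundary for all $\tau\in[0,1]$, then $\Phi$ has a fixed point.

\begin{proof}[Proof of Theorem \ref{thm:jets}]
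We first show that every sufficiently small polynomial $P$ of degree at most $k$ equals $Jh$ for some small solution $h\in\cX$ of $\cH(h)=0$. By Lemma \ref{lem:linear}(iv), $J$ has a linear right inverse $S$ with values in $\ker L$. For $T\ge1$, with $\chi_T=\chi_T(x_1)$, define
\[
 \Phi(h):=SP-(1-SJ)\mathcal R\bigl(\chi_T\cN(h)\bigr),\qquad\|h\|_\cX\le\rho .
\]
By \eqref{eq:Nlip} and Lemma \ref{lem:linear}(iii), $\Phi$ is the sum of a strict contraction and a continuous compact map when $\rho$ is small, independently of $T$.

Suppose that $h=\tau\Phi(h)$ with $\tau\in[0,1]$ and $\|h\|_\cX=\rho$. Then
\[
 Lh=-\tau\chi_T\cN(h),\qquad\|Lh\|_\cY\le C\rho^2,\qquad\cI(0)^{1/2}\le C|P|+C\rho^2 .
\]
Given $c_1\in\R$, let $a$ be the indicator of the interval between $0$ and $c_1$, convolved with a fixed mollifier. The $L^1$ norms of $a'$, $a''$ and $(\chi_Ta)'$ are bounded independently of $c_1$ and $T$. By \eqref{eq:Nflux},
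\[
 |\langle Lh,a\,\partial_1h\rangle|\le|\langle\cN(h),\chi_Ta\,\partial_1h\rangle|\le C\rho^3 .
\]
Lemma \ref{lem:linear}(ii) and the bound on $\cI'$ now give
\[
 |\cI(c_1)-\cI(0)|\le C\rho^3 ,
\]
uniformly in $c_1$ and $T$. By Lemma \ref{lem:linear}(i), $\rho\le C|P|+C\rho^{3/2}$. This is impossible if we fix $\rho$ small and then take $|P|$ small, both independently of $T$.

Hence $\Phi$ has a fixed point $h^T$. It satisfies $\|h^T\|_\cX\le\rho$, $Jh^T=P$, and $\cH(h^T)=(1-\chi_T)\cN(h^T)$, which vanishes for $|x_1|\le T$. Along a sequence $T\to\infty$, the $h^T$ converge in $C^{k+1}_{\rm loc}$ to some $h$ with $\|h\|_\cX\le\rho$ and $Jh=P$. By dominated convergence in \eqref{eq:H} and \eqref{eq:sing}, $\cH(h)=0$. Taking $\rho<1/4$, the graphs $t=j+h_j(x)$ are disjoint, and their union is an entire $s$-minimal surface.

Finally, let $P$ be the Taylor polynomial of order $k$ of $g(rx)/r$ at $0$. Since $|P|=O(r)$, the construction applies for small $r$. Translate the resulting surface down by one unit and dilate it by the factor $r$. The sheet $j=1$ becomes the graph of $u(x)=rh_1(x/r)$, which has the required Taylor polynomial.
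\end{proof}

\end{document}
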